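\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,stmaryrd,hyperref}
\usepackage[letterpaper,hmargin=1.0in,vmargin=1.0in]{geometry}
\parskip \smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}
\numberwithin{equation}{section}

\def\ind{{\mathbf 1}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\boo}{\mathbf{0}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\rd}{{\rm d}}

\begin{document}
\title{The slow bond problem without exact solvability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The slow bond problem asks whether an arbitrarily weak perturbation along a line can change the growth rate of a model in the KPZ class. For TASEP and for Ulam's problem the answer is yes, and the proofs use estimates that come from exact formulas. The same answer is predicted for general short range disorder. The perturbation is marginal, so the fluctuation exponents alone do not decide the question.

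We prove the prediction for a class of models with no known exact solution or explicit stationary measure: Last Passage Percolation with quadratic action in a Poisson field with an arbitrary bounded weight distribution. Every reinforcement of a line strictly increases the time constant, and in every dimension the same holds for a hyperplane. The proof uses neither planarity nor an a priori lower bound on fluctuations. Integration by parts gives upper bounds of KPZ order with no logarithmic loss. If the defect were invisible, matching lower bounds would follow, and we use them to build near geodesics on all scales whose combined gain is too large.
\end{abstract}

\section{Introduction}

Slowing one edge of the Totally Asymmetric Simple Exclusion Process (TASEP) from rate $1$ to rate $1-\e$ is about the smallest change one can make to a driven particle system. Janowsky and Lebowitz~\cite{JL92} asked whether it is already enough to lower the macroscopic current. Simulations pointed to a threshold near $\e=0.2$~\cite{HTdN}, but Basu, Sidoravicius and Sly~\cite{BSS14} proved that the current drops for every $\e>0$, and proved the analogous result for Ulam's problem. Sarkar, Sly and Zhang~\cite{SSZ} then showed that the drop is smaller than every power of $\e$, in line with the essential singularity predicted in~\cite{CLST}. These proofs are written in terms of Last Passage Percolation (LPP). There the slow bond becomes a line of slightly larger weights, and one asks whether this line changes the time constant.

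In this form the question makes sense for any model of paths in a random medium. Early numerical work on directed polymers suggested a positive threshold~\cite{K85}, while a renormalization argument of Hwa and Nattermann~\cite{HN95} predicts that every attractive line pins the path, whatever the short range disorder. The difficulty is a coincidence of exponents. A planar geodesic of length $n$ should visit a given line about $n^{1/3}$ times, and its passage time should fluctuate by $n^{1/3}$ as well. To decide between the two effects one needs fluctuation estimates that are accurate up to constants, and \cite{BSS14,SSZ} take these from exact formulas. Much less is known for general disorder. Alexander and Y{\i}ld{\i}r{\i}m~\cite{AY15} bound the threshold for lattice polymers at high temperature, and Ahlberg, Damron and Sidoravicius~\cite{ADS} treat a positive density of defect lines in first passage percolation. Neither work decides whether one weak line has an effect. In this paper we settle the question for a class of models with general weights.

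Fix $d\ge1$, $b>0$, and a nonzero finite measure $\nu$ on $(0,b]$. Let $\Pi$ be a Poisson process on $\Z\times\R^d\times(0,b]$ whose intensity is the product of counting measure, Lebesgue measure and $\nu$. Set $\xi(k,x)=w$ if $(k,x,w)\in\Pi$, and $\xi(k,x)=0$ if there is no such point. A path is a sequence $\gamma=(\gamma_s,\dots,\gamma_t)$ in $\R^d$, and its passage time is
\begin{equation}\label{e:T}
T(\gamma)=\sum_{s<k<t}\xi(k,\gamma_k)-\frac12\sum_{s<k\le t}|\gamma_k-\gamma_{k-1}|^2 .
\end{equation}
This is an elastic line among point impurities at zero temperature. It is also the variational problem for the inviscid Burgers equation with Poisson kicks, a discrete time version of the model of Bakhtin, Cator and Khanin~\cite{BCK}; see also~\cite{B16}. Let $T_n$ be the largest passage time of a path from $\boo=(0,0)$ to $\bn=(n,0)$. Let $T_n^\e$ be the same quantity after the weights in the slab $|x\cdot e_1|\le 1/2$ have been multiplied by $1+\e$. For $d=1$ this slab is a defect line. By superadditivity the limits
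\[
\mu=\lim_{n\to\infty}\frac1n\E[T_n],\qquad \Xi(\e)=\lim_{n\to\infty}\frac1n\E[T^\e_n]-\mu
\]
exist, and $\mu>0$.

\begin{maintheorem}\label{t:main}
For every $d\ge1$, every $\nu$ as above and every $\e>0$, we have $\Xi(\e)>0$.
\end{maintheorem}

To our knowledge this is the first proof that an arbitrarily weak defect line changes the time constant in a planar model with general weights. It follows that the reinforced geodesic is pinned: since $T_n^\e-T_n$ is at most $\e b$ times its number of visits to the slab, it spends there an expected fraction of time at least $\Xi(\e)/(\e b)-o(1)$. The width of the slab plays no role, because rescaling space only changes $\nu$. By monotonicity the theorem also holds if the path instead receives an additive reward $\e$ at each visit to the slab.

We do not obtain the rate $e^{-c/\e}$ predicted for $d=1$. We also do not treat lattice LPP, because our argument uses a continuous shear symmetry of the environment.

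\subsection{Proof Sketch}

We follow the overall plan of~\cite{BSS14}. Let $T_n^{\e,a}$ be the passage time with the defect moved to $x\cdot e_1=a$. If $\Xi(\e)=0$ and $\E[T_n]\ge\mu n-Cn^{1/3}$, then the integral of $\E[T_n^{\e,a}-T_n]$ over $|a|\le Rn^{2/3}$ is $O(n)$. Now suppose that a positive fraction of the blocks of length $\ell$ along the geodesic contain an almost optimal detour, reaching distance of order $\ell^{2/3}$ from the geodesic. These detours contribute $cn$ to the integral. For a given $a$, detours of very different scales occur at different times, so their contributions add up. Enough scales then give a contradiction. The averaging over $a$ and the separation of scales are ideas of~\cite{BSS14}. The work here is to carry out the plan without exact formulas, and there are three parts to it.

First we need upper bounds on fluctuations. Moving an endpoint is equivalent to shearing the Poisson points. We integrate by parts along this shear with the Mecke formula. The contributions of the points shared by two geodesics cancel, apart from that of the point where they separate. As there is only one such point, the increments of the passage time are at most Brownian. The exponents $1/3$ and $2/3$ follow as upper bounds, with no logarithmic factors.

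Next we need lower bounds. For $d\ge2$ the true fluctuations are believed to be much smaller than $n^{1/3}$, so these cannot be expected to hold unconditionally. We derive them from the assumption $\Xi(\e)=0$. It forces $\E[T_m]\le\mu m-cm^{1/3}$, and a Peierls argument turns this into $\P[T_m\ge\mu m+cm^{1/3}]\ge c$. By stacking such events we can plant a very thin \emph{ridge} whose excess weight is any multiple of $\ell^{1/3}$, at a cost in probability that does not depend on $\ell$.

Finally we build the detours. In a typical block we plant two ridges, near the beginning and near the end. Every optimal path must then visit both, which makes the problem local. Between them, and off to one side, we grow a third ridge piece by piece. We stop shortly before the geodesic would switch to it, and at that moment the route through the third ridge is the required detour. This use of local modifications is in the spirit of Aizenman and Grimmett~\cite{AG91}. It replaces the barriers and planar arguments of~\cite{BSS14}.

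\subsection*{Organisation of the paper}
Section~\ref{s:prelim} fixes notation, states the bound on increments and derives the estimates we need for the unperturbed model. The detours are constructed in Section~\ref{s:near}, and Theorem~\ref{t:main} is proved in Section~\ref{s:main}. The bound on increments is proved in Section~\ref{s:incr}, independently of the other results.

\section{Notation and Preliminaries}\label{s:prelim}

We write $\llbracket s,t\rrbracket=[s,t]\cap\Z$. Throughout, $u=(s,x)$ and $v=(t,y)$ denote points of $\Z\times\R^d$. For $s<t$ let $T_{u,v}$ be the maximum of \eqref{e:T} over paths from $u$ to $v$, and set $T_{u,u}=0$. A maximizing path is a \emph{geodesic}, and the segment from $u$ to $v$ is its \emph{chord}. A geodesic is linear between the Poisson points that it collects, and only finitely many points are close enough to the chord to matter. So geodesics exist, and $T_{u,v}$ is continuous in $x$ and $y$. The values of two different sets of collected points differ by a nonconstant polynomial in their positions. Hence for fixed endpoints the geodesic is almost surely unique. We denote the geodesic from $\boo$ to $\bn$ by $\Gamma_n$.

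The weights at the endpoints are not counted in \eqref{e:T}. Thus for a point $w$ at an intermediate time,
\begin{equation}\label{e:concat}
T_{u,w}+T_{w,v}\le T_{u,v},\qquad\text{and}\qquad T_{u,v}\le T_{u,w}+T_{w,v}+b\ \text{ if $w$ is on a geodesic from $u$ to $v$.}
\end{equation}
We center the passage times by setting
\[
Z_{u,v}=T_{u,v}+\frac{|y-x|^2}{2(t-s)}-\mu(t-s),\qquad Z_n=Z_{\boo,\bn}=T_n-\mu n .
\]
If $w$ has time $k\in(s,t)$ and lies at distance $\delta$ from the position of the chord at that time, then
\begin{equation}\label{e:parab}
T_{u,w}+T_{w,v}-T_{u,v}=Z_{u,w}+Z_{w,v}-Z_{u,v}-\frac{\delta^2}{2}\Big(\frac1{k-s}+\frac1{t-k}\Big).
\end{equation}
Adding an affine function of time to a path changes the second sum in \eqref{e:T} by an amount that depends only on the endpoints. Therefore the law of the field $Z$ is invariant under the maps $(k,x)\mapsto(k+k_0,x+x_0+k\theta)$. It is also invariant under time reversal. In particular $Z_{u,v}$ has the law of $Z_{t-s}$.

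Let $T^{\e,a}$ denote passage times after the weights in $|x\cdot e_1-a|\le1/2$ have been multiplied by $1+\e$. The sequence $\E[T_n^{\e,a}]$ is superadditive. Using the first and last steps to move by $ae_1$ shows that $\E[T^\e_{n+2}]\ge\E[T_n^{\e,a}]-a^2$. Hence
\begin{equation}\label{e:super}
\E[T_n^{\e,a}]\le(\mu+\Xi(\e))n\qquad\text{for all $n$ and $a$.}
\end{equation}

The letters $C,c$ denote positive constants whose values may change between occurrences. They depend only on $d$, $b$ and $\nu$, and from Section~\ref{s:near} on also on $\e$.

\subsection{Results on the unperturbed LPP}

All our upper bounds come from the next estimate, which is proved in Section~\ref{s:incr}.

\begin{proposition}\label{p:incr}
For $u=(s,x)$, $v=(t,y)$, $v'=(t,y')$ with $s<t$, and every $\lambda\in\R$,
\[
\E\big[e^{\lambda(Z_{u,v'}-Z_{u,v})}\big]\le e^{4b^{3/2}\lambda^2|y'-y|}.
\]
\end{proposition}

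By time reversal the same holds for increments in $x$. Dudley's inequality for processes with sub-Gaussian increments~\cite[Theorem 8.1.6]{V18} then gives, for any $s<t$ and any balls $B,B'$ of radius $r$,
\begin{equation}\label{e:mod}
\P\Big[\sup_{x,x'\in B,\ y,y'\in B'}|Z_{(s,x),(t,y)}-Z_{(s,x'),(t,y')}|>h\Big]\le Ce^{-ch^2/r}.
\end{equation}

\begin{lemma}\label{l:kpz}
For all $n\ge1$ and $h>0$ we have:
\begin{enumerate}
\item[(i)] $-Cn^{1/3}\le\E[Z_n]\le0$.
\item[(ii)] $\P[\max_k|\Gamma_n(k)|>hn^{2/3}]\le Ce^{-ch^3}$.
\item[(iii)] $\P[|Z_n|>hn^{1/3}]\le Ce^{-ch^{3/2}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The upper bound is superadditivity. By \eqref{e:concat} and \eqref{e:parab},
\[
Z_{2n}\le b+\sup_z\big(Z_{\boo,(n,z)}+Z_{(n,z),(2n,0)}-|z|^2/n\big).
\]
Applying \eqref{e:mod} to the balls of radius $2^jn^{2/3}$, $j\ge0$, gives $\E[Z_{2n}]\le2\E[Z_n]+Cn^{1/3}$. Iterate this and use $\E[Z_N]/N\to0$.

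(ii) We may take $h$ large. Bisect $\llbracket0,n\rrbracket$ repeatedly, splitting an interval $\llbracket s,t\rrbracket$ with $t-s\ge2$ at $k=\lfloor(s+t)/2\rfloor$. In generation $j\ge0$ there are at most $2^j$ such intervals, of length at most $2^{1-j}n$. Put $R=hn^{2/3}$ and $r_j=2^{-j/3}R/5$, so that $\sum_jr_j<R$.

Suppose $\Gamma_n$ leaves the ball of radius $R$. Then for some $j$ there is an interval of generation $j$ with the following property. The points $u,v$ of $\Gamma_n$ at its ends lie in this ball, and the point $w$ of $\Gamma_n$ at time $k$ is at distance $\delta\ge r_j$ from the point $w'$ of the chord from $u$ to $v$ at time $k$. By \eqref{e:concat} and \eqref{e:parab},
\[
(Z_{u,w}-Z_{u,w'})+(Z_{w,v}-Z_{w',v})\ge2^j\delta^2/n-b\ge2^{j-1}\delta^2/n .
\]
Fix $r\ge r_j$ and cover the ball by at most $C2^{jd/3}$ balls of radius $r$. By \eqref{e:mod}, the probability that a given interval admits such points with $\delta\in[r,2r]$ is at most $C2^{2jd/3}e^{-c4^jr^3/n^2}$. Since $4^jr_j^3/n^2=2^jh^3/125$, summing over $r\in\{r_j,2r_j,4r_j,\dots\}$, over the intervals and over $j$ proves (ii).

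(iii) Let $R=h^{1/2}n^{2/3}$, and let $\tilde T$ be the passage time from $(0,3Re_1)$ to $(n,3Re_1)$. If the paths in $T_n$ and $\tilde T$ are required to stay within $R$ of their chords, the two passage times become independent and identically distributed. By (ii), each is changed by this restriction with probability at most $Ce^{-ch^{3/2}}$. So if $T_n^*$ is an independent copy of $T_n$, then \eqref{e:mod} gives
\[
\P[|T_n-T_n^*|>hn^{1/3}]\le\P[|T_n-\tilde T|>hn^{1/3}]+Ce^{-ch^{3/2}}\le Ce^{-ch^{3/2}}.
\]
By Jensen's inequality $T_n-\E[T_n]$ satisfies a bound of the same form, and (i) completes the proof.
\end{proof}

Together with \eqref{e:mod}, part (iii) shows that for balls $B,B'$ of radius $(t-s)^{2/3}$,
\begin{equation}\label{e:window}
\P\Big[\sup_{x\in B,\,y\in B'}|Z_{(s,x),(t,y)}|>h(t-s)^{1/3}\Big]\le Ce^{-ch^{3/2}}.
\end{equation}
We need a version that is uniform over all pairs of points in a time interval. For an integer interval $I$ of length $\ell$ and $z\in\R^d$, let
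\[
Y(I,z)=\sup\frac{|Z_{u,v}|}{\ell^{1/3}\big(1+\ell^{-2/3}(|x-z|+|y-z|)\big)},
\]
where the supremum is over all $u,v$ with $s<t$ in $I$.

\begin{lemma}\label{l:Y}
We have $\P[Y(I,z)>h]\le Ce^{-c\sqrt h}$. Moreover, suppose that $Y(I,z)\le K$ and $|x-z|,|y-z|\le r\ell^{2/3}$, where $K,r\ge1$ and $s<t$ are in $I$. Then at each time $k$, every geodesic from $u$ to $v$ is within distance
\begin{equation}\label{e:dev}
CK\sqrt{r\theta}\,\ell^{2/3},\qquad\theta=\min(k-s,t-k)/\ell,
\end{equation}
of its chord.
\end{lemma}

\begin{proof}
Take $I=\llbracket0,\ell\rrbracket$ and $z=0$. Define $Y^*$ like $Y$, but using only pairs $(s,t)=(i2^j,(i+1)2^j)$, and with the factor $\ell^{1/3}$ replaced by $\ell^{1/12}2^{j/4}$. Write $q=\ell/2^j$. For given $j$, the endpoints with $1+\ell^{-2/3}(|x|+|y|)\in[r,2r]$ are covered by $Cq(rq^{2/3})^{2d}$ sets of the kind appearing in \eqref{e:window}. For each of these sets we apply \eqref{e:window} with $hrq^{1/12}$ in place of $h$. Summing over $j$ and dyadic $r$ gives $\P[Y^*>h]\le Ce^{-ch}$.

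A general interval $[s,t]$ splits into dyadic intervals, with at most two of each length. Following the chord gives $Z_{u,v}\ge-CY^*\ell^{1/3}(1+\ell^{-2/3}(|x|+|y|))$. For the other direction, let $\delta$ be the largest distance of a geodesic from its chord at the division times. Then
\[
Z_{u,v}\le CY^*\ell^{1/3}\big(1+\ell^{-2/3}(|x|+|y|+\delta)\big)+C\log(2\ell)-2\delta^2/\ell .
\]
Maximizing over $\delta$ yields $Y\le C(1+Y^*)^2$, which proves the tail bound.

Finally, let $\delta$ be the distance from the chord at time $k$. By \eqref{e:concat} and \eqref{e:parab} we have $\delta^2/(2\theta\ell)\le b+CK\ell^{1/3}(r+\delta\ell^{-2/3})$, and this implies \eqref{e:dev}.
\end{proof}

The last lemma of this section says that a long geodesic mostly passes through typical regions. Let $n=N\ell$ and $W=\ell^{2/3}$. For $0\le i<N$ we call $\llbracket i\ell,(i+1)\ell\rrbracket$ the $i$-th \emph{block}. For $0\le i\le N$ let $z_i$ be a point of $W\Z^d$ nearest to $\Gamma_n(i\ell)$.

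\begin{lemma}\label{l:typical}
There are constants $K_0,p_0>0$ with the following property. Let $\cF_0,\dots,\cF_{N-1}$ be independent $\sigma$-algebras such that the points of $\Pi$ with times in $(i\ell,(i+1)\ell)$ are $\cF_i$-measurable. For $z\in W\Z^d$, let $\cE_{i,z}\in\cF_i$ have probability at least $1-p_0$. Then
\[
\sum_{i<N}\P\big[\cE_{i,z_i}\text{ holds and }|z_{i+1}-z_i|\le K_0W\big]\ge N/2 .
\]
\end{lemma}

\begin{proof}
Let $X_i(z,z')$ be the supremum of $\ell^{-1/3}Z_{(i\ell,x),((i+1)\ell,y)}$ over $x,y$ in the cubes of side $W$ centered at $z,z'$. By \eqref{e:window}, $\E[e^{2X_i(z,z')}]\le C$. Writing $\zeta_i=(z_{i+1}-z_i)/W$, we get from \eqref{e:concat} that
\[
\ell^{-1/3}Z_n\le\sum_{i<N}\big(X_i(z_i,z_{i+1})+C-|\zeta_i|^2/4\big).
\]
Take $A>0$ and $p_0=e^{-2A}$. Let $Q$ be the supremum of
\[
\sum_{i<N}\big(X_i(z_i,z_{i+1})+A\ind[\cE_{i,z_i}^c]-|\zeta_i|^2/8\big)
\]
over all sequences $(z_i)$ in $W\Z^d$ that start at $0$. Bound $e^Q$ by the sum over these sequences, and use independence and the Cauchy--Schwarz inequality. This gives $\E[e^Q]\le C^N$ with $C$ independent of $A$, so $\E[Q]\le CN$. For the sequence given by $\Gamma_n$, Lemma~\ref{l:kpz}(i) now yields
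\[
\E\Big[\sum_{i<N}\big(A\ind[\cE_{i,z_i}^c]+|\zeta_i|^2/8\big)\Big]\le\E[Q]+CN-\ell^{-1/3}\E[Z_n]\le CN .
\]
With the last constant $C$, choose $A=K_0^2/8=2C$.
\end{proof}

\section{Local near geodesics}\label{s:near}

In this section and the next we fix $\e>0$ and assume, for a contradiction, that $\Xi(\e)=0$. By \eqref{e:super} and Lemma~\ref{l:kpz}(i), this means that
\begin{equation}\label{e:nopin}
\E[T_n^{\e,a}-T_n]\le-\E[Z_n]\le Cn^{1/3}\qquad\text{for all $n$ and $a$.}
\end{equation}

\subsection{Upper tail of the passage time}

\begin{lemma}\label{l:upper}
There is $c_1>0$ such that $\P[Z_m\ge c_1m^{1/3}]\ge c_1$ for all large $m$.
\end{lemma}

\begin{proof}
Write $\sigma=m^{1/3}$ and $W=m^{2/3}$. We first show that $Z_m$ is often negative. By Lemma~\ref{l:kpz} there is $R$ such that, for large $m$, with probability at least $1/2$ we have $T_m\ge\mu m/2$ and $\Gamma_m$ stays within $RW-1$ of $0$. On this event the weights on $\Gamma_m$ sum to at least $\mu m/2$, so
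\[
\int_{-RW}^{RW}(T_m^{\e,a}-T_m)\,\rd a\ge\e\mu m/2 .
\]
Comparing with the first inequality in \eqref{e:nopin} gives $\E[Z_m]\le-c\sigma$. Since $\E[Z_m^2]\le C\sigma^2$, we get $\P[Z_m\le-c\sigma]\ge c$. Call a pair $(i,z)$ \emph{deficient} if
\[
Z_{(im,x),((i+1)m,y)}\le-\kappa\sigma\qquad\text{whenever }|x-z|,|y-z|\le\kappa W .
\]
By \eqref{e:mod} we can fix $\kappa>0$ so that for large $m$ each pair is deficient with probability at least $\kappa$.

Suppose the lemma fails. Then along some sequence $m\to\infty$ we have $\P[Z_m\ge\eta\sigma]\to0$ for every $\eta>0$. Fix a large integer $M$, and then take $m$ large in this sequence. The constants below do not depend on $M$. We claim that each of the following events has probability at least $3/4$.
\begin{enumerate}
\item[(1)] $Z_{Mm}\ge-CM^{1/3}\sigma$, and $\Gamma_{Mm}$ stays in the ball $B$ of radius $CM^{2/3}W$ about $0$.
\item[(2)] $Z_{(im,x),((i+1)m,y)}\le\sigma/M$ for all $0\le i<M$ and $x,y\in B$.
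\end{enumerate}
For (1) this is Lemma~\ref{l:kpz}. For (2), use \eqref{e:mod} to reduce to a net in $B\times B$ whose size does not depend on $m$, and then use the choice of the sequence.

Assume that both events hold. Let $x_i=\Gamma_{Mm}(im)$ and $Z^i=Z_{(im,x_i),((i+1)m,x_{i+1})}$. By \eqref{e:concat},
\[
\sum_{i<M}\Big(|Z^i|+\frac{|x_{i+1}-x_i|^2}{2m}\Big)\le CM^{1/3}\sigma .
\]
Consequently
\begin{equation}\label{e:few}
\#\{i:Z^i\le-\kappa\sigma\}\le CM^{1/3},\qquad\sum_{i<M}|x_{i+1}-x_i|\le CM^{2/3}W .
\end{equation}
Define points $y_i$ of the grid $(\kappa W/\sqrt d)\Z^d$ as follows. Set $y_0=0$. Let $y_{i+1}=y_i$ if $|x_{i+1}-y_i|\le\kappa W$, and otherwise let $y_{i+1}$ be a grid point nearest to $x_{i+1}$. Between two changes of $y_i$, the points $x_i$ travel a distance at least $\kappa W/2$. So by \eqref{e:few} there are at most $CM^{2/3}$ changes, and $(y_i)$ belongs to a deterministic family of at most $\exp(CM^{2/3}\log M)$ sequences with this property.

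For a fixed sequence in the family, at least $M/2$ indices have $y_{i+1}=y_i$. The corresponding pairs $(i,y_i)$ are deficient independently, so at least $\kappa M/4$ of them are deficient except with probability $e^{-cM}$. For large $M$, with probability at least $3/4$ this holds for all sequences in the family at once. On the intersection with (1) and (2), at least $\kappa M/4$ indices have $Z^i\le-\kappa\sigma$. This contradicts \eqref{e:few} when $M$ is large.
\end{proof}

By Lemma~\ref{l:kpz}(ii) we can now fix $R_0$ such that the following holds for large $m$. Consider the \emph{box} $\llbracket0,m\rrbracket\times\{|x|\le R_0m^{2/3}\}$. With probability at least $c_1/2$, it contains a path from $(0,0)$ to $(m,0)$ with passage time at least $\mu m+c_1m^{1/3}$.

This event is increasing, and it depends only on the points in the box with times in $(0,m)$. By the Harris--FKG inequality for Poisson processes~\cite[Theorem 20.4]{LP}, conditioning on it makes the configuration stochastically larger. By Strassen's theorem~\cite{KKO}, we can therefore use independent extra randomness to \emph{add} points to $\Pi$ in this part of the box so that the result has the conditional law. We call this \emph{upgrading} the box, and we use the same term for its translates. Upgrading $j$ boxes with disjoint open time intervals produces a configuration whose law has density at most $(2/c_1)^j$ with respect to that of $\Pi$.

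\subsection{Construction of the detours}

Let $n$ be a multiple of $\ell$, and from now on write $\sigma=\ell^{1/3}$ and $W=\ell^{2/3}$. Given a constant $D$, put
\begin{equation}\label{e:eta}
\eta=\min\Big\{\frac1{10},\frac{\e\mu}{1080D}\Big\}.
\end{equation}

\begin{definition}\label{d:good}
The $i$-th block is \emph{good at} $z\in W\Z^d$ if there are times $i\ell<s<i\ell+\ell/2<t<(i+1)\ell$ and a path $\pi$ from $(s,\Gamma_n(s))$ to $(t,\Gamma_n(t))$ such that:
\begin{enumerate}
\item[(a)] $|\Gamma_n(k)-z|\le DW/10$ for all $k\in\llbracket s,t\rrbracket$.
\item[(b)] $T(\pi)\ge T(\Gamma_n|_{\llbracket s,t\rrbracket})-9\eta\sigma$.
\item[(c)] The sum of $\xi(k,\pi_k)$ over those $k\in(s,t)$ with $(\pi_k-z)\cdot e_1\in[DW/3,2DW]$ is at least $\mu\ell/20$.
\end{enumerate}
The block is \emph{good} if it is good at some $z$.
\end{definition}

\begin{proposition}\label{p:good}
There are $D,c_2>0$ and an integer $L$ such that the following holds for all large $m$. If $\ell=8L^4m$ and $n$ is a multiple of $\ell$, then the expected number of good blocks is at least $c_2n/\ell$.
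\end{proposition}

\begin{proof}
We choose large constants in the order $K,D,L$, and then take $m$ large. The constants $C,c$ depend on none of these. We write $C'$ for constants that may depend on $K$ and $D$, but not on $L$, $m$ or $n$.

Fix $i$ and $z$, and use coordinates in which $(i\ell,z)$ is the origin. In these coordinates $\Gamma_n$ joins two points that we call $u_*$ and $v_*$. Let $M=L^2$. A \emph{ridge} is a column of $M$ consecutive boxes with a common axis. It has duration $Mm=\ell/(8L^2)$ and radius $R_0m^{2/3}\le CL^{-8/3}W\le W$. If all its boxes are upgraded, the passage time between the ends of its axis is at least
\begin{equation}\label{e:ridge}
\mu Mm+c_1Mm^{1/3}=\mu Mm+\tfrac12c_1L^{2/3}\sigma .
\end{equation}
We use three ridges:
\begin{itemize}
\item $\cR_1$ has axis $x=0$ and starts at time $\ell/4$.
\item $\cR_2$ has axis $x=DWe_1$ and starts at time $\ell/2$.
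\item $\cR_3$ has axis $x=0$ and ends at time $3\ell/4$.
\end{itemize}
For $0\le j\le M$, let $\Pi^{(j)}$ be obtained from $\Pi$ by upgrading all boxes of $\cR_1$ and $\cR_3$ and the first $j$ boxes of $\cR_2$. Thus $\Pi\subseteq\Pi^{(0)}\subseteq\dots\subseteq\Pi^{(M)}$. The extra randomness is taken independently for different boxes and different $(i,z)$. A superscript $(j)$ refers to $\Pi^{(j)}$, and quantities without a superscript refer to $\Pi$. The geodesic $\Gamma^{(j)}$ from $u_*$ to $v_*$ in $\Pi^{(j)}$ is almost surely unique, by absolute continuity.

Let $\tau=\ell/(8L)$, and let $\cE_{i,z}$ be the event that the following both hold.
\begin{enumerate}
\item[(E1)] $Y(I,0)\le K$ when $I$ is $\llbracket0,\ell\rrbracket$, $\llbracket\ell/4,\ell/4+\tau\rrbracket$ or $\llbracket3\ell/4-\tau,3\ell/4\rrbracket$.
\item[(E2)] $|Z_{u,v}|\le\eta\sigma$ and $|Z^{(M)}_{u,v}|\le\eta\sigma$ whenever $u,v$ lie in the same box of $\cR_2$ and $s<t$.
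\end{enumerate}
By Lemma~\ref{l:Y} we can choose $K$ so that (E1) fails with probability at most $p_0/2$. We have $\sigma=2L^{4/3}m^{1/3}$, and upgrading one box changes the law by a bounded density. So Lemma~\ref{l:Y} at scale $m$ shows that (E2) fails with probability at most $CL^2\exp(-c\eta^{1/2}L^{2/3})$, which is less than $p_0/2$ for large $L$. Thus Lemma~\ref{l:typical} applies to the events $\cE_{i,z}$.

In Steps 1--4 we assume that
\begin{equation}\label{e:assume}
z_i=z,\qquad|z_{i+1}-z_i|\le K_0W,\qquad\cE_{i,z}\text{ holds},
\end{equation}
and show that the block is good at $z$ in one of the configurations $\Pi^{(j)}$. Write $\hat T_{u,v}=T_{u,v}-\mu(t-s)$. By (E1), for $u,v$ in the block,
\begin{equation}\label{e:rough}
|\hat T_{u,v}|\le C'\sigma\qquad\text{if }|x|,|y|\le2DW\text{ and }t-s\ge\ell/10 .
\end{equation}

\medskip\noindent\textbf{Step 1: the position of an endpoint inside $\cR_1$ or $\cR_3$ hardly matters.}
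We claim that
\begin{equation}\label{e:cont}
\begin{aligned}
|\hat T_{u,v}-\hat T_{u',v}|&\le\eta\sigma\qquad\text{for }u,u'\in\cR_1,\ v\in\cR_2\cup\cR_3,\\
|\hat T_{u,v}-\hat T_{u,v'}|&\le\eta\sigma\qquad\text{for }u\in\cR_1\cup\cR_2,\ v,v'\in\cR_3 .
\end{aligned}
\end{equation}
We prove the first line; the second is its time reversal. Let $w=(\ell/4+\tau,x^*)$ be on a geodesic from $u$ to $v$. By \eqref{e:dev}, $|x^*|\le C'L^{-1/2}W$. By \eqref{e:concat},
\[
\hat T_{u,v}-\hat T_{u',v}\le\hat T_{u,w}-\hat T_{u',w}+b .
\]
Condition (E1) for $\llbracket\ell/4,\ell/4+\tau\rrbracket$ gives $|Z_{u,w}|,|Z_{u',w}|\le C'L^{-1/6}\sigma$. The times from $u$ and $u'$ to $w$ lie in $[(1-1/L)\tau,\tau]$, and the positions of $u,u'$ have norm at most $CL^{-8/3}W$. So the quadratic terms in $Z_{u,w}$ and $Z_{u',w}$ both differ from $|x^*|^2/(2\tau)$ by at most $C'\sigma/L$. Altogether $\hat T_{u,v}-\hat T_{u',v}\le C'L^{-1/6}\sigma+b\le\eta\sigma$. Exchanging $u$ and $u'$ proves the claim.

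\medskip\noindent\textbf{Step 2: every $\Gamma^{(j)}$ meets $\cR_1$ and $\cR_3$.}
Let $u_0,v_0$ be the points of $\Gamma_n$ at times $0$ and $\ell$. By \eqref{e:assume} their positions have norm at most $DW$ if $D$ is large. Let $u=(s,x)$ belong to $\{u_0\}\cup\cR_1\cup\cR_2$. By \eqref{e:concat},
\[
T_{u_*,u_0}+T_{u_0,u}+T_{u,v_*}\le T_{u_*,v_*}\le T_{u_*,u_0}+T_{u_0,v_0}+T_{v_0,v_*}+2b .
\]
With \eqref{e:rough} this gives $T_{u,v_*}\le T_{v_0,v_*}+\mu(\ell-s)+C'\sigma$. In $\Pi^{(j)}$ we may go from $u$ to the start of $\cR_3$, along $\cR_3$, and then through $v_0$ to $v_*$. By \eqref{e:ridge} and \eqref{e:rough},
\[
T^{(j)}_{u,v_*}\ge T_{v_0,v_*}+\mu(\ell-s)+\big(\tfrac12c_1L^{2/3}-C'\big)\sigma .
\]
For large $L$ we conclude that
\begin{equation}\label{e:better}
T^{(j)}_{u,v_*}>T_{u,v_*}+b\qquad\text{for all }u\in\{u_0\}\cup\cR_1\cup\cR_2 .
\end{equation}
Taking $u=u_0$ shows that $T^{(j)}_{u_*,v_*}>T_{u_*,v_*}$, so $\Gamma^{(j)}$ meets some ridge. Let $u$ be its last point in a ridge. After $u$ it collects no added points, so $T^{(j)}_{u,v_*}=T_{u,v_*}$. By \eqref{e:better}, $u$ must lie in $\cR_3$. The time reversed argument shows that $\Gamma^{(j)}$ meets $\cR_1$.

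\medskip\noindent\textbf{Step 3: growing $\cR_2$ until there is a near tie.}
Let $p$ be the last point of $\Gamma^{(0)}$ in $\cR_1$, and let $q$ be its first point in $\cR_3$. Between them $\Gamma^{(0)}$ collects no added points, so this part of it is a geodesic for $\Pi$. By \eqref{e:dev} it stays within $CKW\le DW/10$ of the axis $x=0$. In particular $\Gamma^{(0)}$ avoids $\cR_2$.

For $u\in\cR_1$ and $v\in\cR_3$ define
\[
S_j(u,v)=\sup_{w,w'\in\cR_2}\big(T_{u,w}+T^{(j)}_{w,w'}+T_{w',v}\big),\qquad G_j(u,v)=T_{u,v}-S_j(u,v),
\]
where either $w=w'$ or $w$ is earlier than $w'$. Thus $G_j$ is the cost of a detour through $\cR_2$. By \eqref{e:cont},
\begin{equation}\label{e:gapcont}
|G_j(u,v)-G_j(p,q)|\le4\eta\sigma .
\end{equation}
We make three observations about $G_j(p,q)$.

First, $S_0(p,q)\le\sup_{w\in\cR_2}(T_{p,w}+T_{w,q})$, because $\Pi^{(0)}$ and $\Pi$ agree during the time span of $\cR_2$. By \eqref{e:parab} and (E1), $G_0(p,q)\ge(cD^2-CKD)\sigma\ge\sigma$ for large $D$.

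Second, take $w,w'$ to be the ends of the axis of $\cR_2$. Then \eqref{e:ridge} and \eqref{e:rough} give $G_M(p,q)<0$ for large $L$.

Third, $S_{j+1}\le S_j+3\eta\sigma$. Indeed, consider a geodesic for $\Pi^{(j+1)}$ from $w$ to $w'$. If it meets the $(j+1)$-th box, replace the part between its first and last points in that box by a geodesic for $\Pi$. By (E2), the passage time of the resulting path in $\Pi^{(j)}$ is at least $T^{(j+1)}_{w,w'}-2\eta\sigma-2b$.

Let $j$ be the largest index with $G_j(p,q)\ge5\eta\sigma$. These observations show that $j$ exists, that $j<M$, and that
\begin{equation}\label{e:tie}
5\eta\sigma\le G_j(p,q)\le8\eta\sigma .
\end{equation}

\medskip\noindent\textbf{Step 4: the block is good at $z$ in $\Pi^{(j)}$.}
Let $u$ be the last point of $\Gamma^{(j)}$ in $\cR_1$ and $v$ its first point in $\cR_3$. If $\Gamma^{(j)}$ met $\cR_2$, then splitting it at its first and last points there would give, by \eqref{e:gapcont} and \eqref{e:tie},
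\[
T^{(j)}_{u,v}\le S_j(u,v)+2b\le T_{u,v}-\eta\sigma+2b<T_{u,v}.
\]
This is impossible, since $\Pi\subseteq\Pi^{(j)}$. So $\Gamma^{(j)}$ avoids $\cR_2$. It therefore has the same passage time in $\Pi^{(0)}$ as in $\Pi^{(j)}$, and hence $\Gamma^{(j)}=\Gamma^{(0)}$. Taking $s,t$ in Definition~\ref{d:good} to be the times of $p,q$, we have condition (a) from Step 3. The passage time of this part of $\Gamma^{(j)}$ is $T_{p,q}$.

Choose $w,w'$ that attain $S_j(p,q)$ to within $\eta\sigma$. Let $\pi$ consist of a geodesic for $\Pi$ from $p$ to $w$, a geodesic for $\Pi^{(j)}$ from $w$ to $w'$, and a geodesic for $\Pi$ from $w'$ to $q$. Then \eqref{e:tie} gives (b).

By \eqref{e:dev}, the first of these three geodesics stays within $CK\sqrt D\,W\le DW/10$ of its chord. So during the second half of its time span, its position has norm at most $2DW$ and first coordinate at least $DW/3$. This half lasts at least $\ell/10$. By \eqref{e:rough}, its passage time is at least $\mu\ell/10-C'\sigma\ge\mu\ell/20$. The sum of the weights on a path is at least its passage time, so (c) holds.

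\medskip\noindent\textbf{Step 5: counting.}
The law of each $\Pi^{(j)}$ has density at most $(2/c_1)^{3M}$ with respect to that of $\Pi$. Hence
\[
\P[\text{\eqref{e:assume} holds}]\le(M+1)(2/c_1)^{3M}\,\P[\text{block $i$ is good at $z$}].
\]
By condition (a) at the middle time of the block, a block is good at no more than $CD^d$ points $z$. We sum over $z$ and $i$ and apply Lemma~\ref{l:typical}. This proves the proposition, with $c_2$ depending on $D$ and $L$ but not on $m$ or $n$.
\end{proof}

\section{Proof of the main theorem}\label{s:main}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Assume that $\Xi(\e)=0$, and take $D,L,c_2$ from Proposition~\ref{p:good}. Fix a large $m$ and set
\[
\ell_j=1000^j\cdot8L^4m,\qquad W_j=\ell_j^{2/3}=100^jW_0 .
\]
Let $N$ be a large integer and $n=\ell_N$. We use the blocks of all the scales $\ell_0,\dots,\ell_{N-1}$.

For each good block of scale $\ell_j$, choose $z,s,t,\pi$ as in Definition~\ref{d:good}. Associate to the block the interval $J=z\cdot e_1+[DW_j/4,3DW_j]$ and the function
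\[
g(a)=\ind[a\in J]\,\big(T^{\e,a}(\pi)-T(\Gamma_n|_{\llbracket s,t\rrbracket})\big).
\]
Each weight counted in (c) is reinforced when $a$ lies in a subinterval of $J$ of length one. So (b), (c) and \eqref{e:eta} give
\begin{equation}\label{e:mass}
\int g(a)\,\rd a\ge\frac{\e\mu\ell_j}{20}-3DW_j\cdot9\eta\ell_j^{1/3}\ge\frac{\e\mu\ell_j}{40}.
\end{equation}

Fix $a$, and consider the good blocks with $a\in J$. We claim that their time intervals $\llbracket s,t\rrbracket$ are disjoint. For blocks of the same scale this is clear. For a block of scale $\ell_j$, condition (a) gives
\[
DW_j/10\le a-\Gamma_n(k)\cdot e_1\le4DW_j\qquad\text{for all }k\in\llbracket s,t\rrbracket,
\]
and these ranges are disjoint for different $j$. This proves the claim. We can therefore substitute all the corresponding paths $\pi$ into $\Gamma_n$ at the same time. Reinforcement does not decrease the remaining weights, so
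\begin{equation}\label{e:add}
T_n^{\e,a}-T_n\ge\sum_{\text{good blocks}}g(a).
\end{equation}

By Lemma~\ref{l:kpz}(ii), there is $R$ independent of $N$ such that the event $\mathcal A=\{\max_k|\Gamma_n(k)|\le Rn^{2/3}\}$ has probability at least $1-c_2/2$. On $\mathcal A$, every interval $J$ lies in $[-R'n^{2/3},R'n^{2/3}]$, where $R'=R+4D$. By Proposition~\ref{p:good}, the number of good blocks of scale $\ell_j$, multiplied by $\ind[\mathcal A]$, has expectation at least $c_2n/(2\ell_j)$. We integrate \eqref{e:add} on $\mathcal A$ and use \eqref{e:mass}. Off $\mathcal A$ we use $T_n^{\e,a}\ge T_n$. This gives
\[
\int_{-R'n^{2/3}}^{R'n^{2/3}}\E[T_n^{\e,a}-T_n]\,\rd a\ge\sum_{j<N}\frac{c_2n}{2\ell_j}\cdot\frac{\e\mu\ell_j}{40}=\frac{c_2\e\mu}{80}\,Nn .
\]
By \eqref{e:nopin}, the left side is at most $CR'n$. None of the constants depends on $N$, so this is a contradiction for large $N$. Since $\Xi(\e)\ge0$, we conclude that $\Xi(\e)>0$.
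\end{proof}

\section{Tail of increments}\label{s:incr}

It remains to prove Proposition~\ref{p:incr}. The tool is the Mecke formula~\cite[Theorem 4.1]{LP}. For measurable $H$ that is nonnegative, or for which the sum below has integrable absolute value, it states that
\begin{equation}\label{e:mecke}
\E\Big[\sum_{p\in\Pi}H(p,\Pi)\Big]=\sum_k\int\nu(\rd w)\int\rd x\ \E\big[H\big((k,x,w),\Pi\cup\{(k,x,w)\}\big)\big].
\end{equation}

For a path $\gamma$ write $\ddot\gamma_k=\gamma_{k+1}-2\gamma_k+\gamma_{k-1}$. Moving $\gamma_k$ to the midpoint of its two neighbours lowers the quadratic cost by $|\ddot\gamma_k|^2/4$, and loses at most $\xi(k,\gamma_k)$. Hence every geodesic satisfies
\begin{equation}\label{e:kick}
|\ddot\gamma_k|\le2\sqrt{\xi(k,\gamma_k)}\le2\sqrt b .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:incr}]
By shear invariance we may take $u=\boo$, $v=\bn$ and $v'=(n,re)$, where $e$ is a unit vector and $r\ge0$. Put
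\[
F=Z_{\boo,\bn},\qquad G_r=Z_{\boo,(n,re)},\qquad\Phi=e^{\lambda(G_r-F)},\qquad\phi(r)=\E[\Phi].
\]
Note that $|G_r-F|\le bn$. Let $\gamma$ and $\gamma'$ be the geodesics from $\boo$ to $\bn$ and to $(n,re)$.

Locally $G_r$ is the maximum of finitely many quadratic polynomials in $r$. Where $\gamma'$ is unique, summation by parts gives
\[
\partial_rG_r=\frac rn-e\cdot(\gamma'_n-\gamma'_{n-1})=-\sum_{k=1}^{n-1}\frac kn\,e\cdot\ddot\gamma'_k .
\]
By \eqref{e:kick} this is bounded, so $\phi$ is Lipschitz, and for almost every $r$,
\begin{equation}\label{e:deriv}
\phi'(r)=-\lambda\,\E\Big[\Phi\sum_{k=1}^{n-1}\frac kn\,e\cdot\ddot\gamma'_k\Big].
\end{equation}
Again by \eqref{e:kick}, the sum is a sum over the Poisson points collected by $\gamma'$, so we may apply \eqref{e:mecke} to it.

Fix $k$ and $w$. Adding the point $(k,x,w)$ increases $F$ by $f(x)$ and $G_r$ by $g(x)$, where
\[
f(x)=\big(w+T_{\boo,(k,x)}+T_{(k,x),\bn}-T_{\boo,\bn}\big)^+,
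\]
and $g$ is defined in the same way with $(n,re)$ in place of $\bn$. These functions are Lipschitz and compactly supported. By \eqref{e:concat} they take values in $[0,b]$.

Almost surely, the following holds for almost every $x$. The geodesics in the enlarged configuration are unique. The one ending at $(n,re)$ collects the new point exactly when $g(x)>0$, and in that case $\nabla g(x)$ equals its second difference at time $k$. Otherwise $\nabla g(x)=0$. The same statements hold for $f$ and the geodesic ending at $\bn$. Writing $\Delta=g-f$, we can thus rewrite \eqref{e:deriv} as
\begin{equation}\label{e:afterMecke}
\phi'(r)=-\lambda\sum_{k=1}^{n-1}\frac kn\int\nu(\rd w)\,\E\Big[\Phi\int e^{\lambda\Delta(x)}\,\partial_eg(x)\,\rd x\Big].
\end{equation}

Let $h=\min(f,g)$, so that $g=h+\Delta^+$. The function $e^{\lambda\Delta}\partial_e\Delta^+$ is the derivative in direction $e$ of a compactly supported Lipschitz function, so its integral vanishes. Integrating the remaining term by parts gives
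\begin{equation}\label{e:ibp}
\int e^{\lambda\Delta}\,\partial_eg\,\rd x=-\lambda\int e^{\lambda\Delta}\,h\,\partial_e\Delta\,\rd x .
\end{equation}
Where $h(x)>0$, both geodesics of the enlarged configuration collect the new point, and $\nabla\Delta(x)$ is the difference of their second differences at time $k$. We insert \eqref{e:ibp} into \eqref{e:afterMecke}, use $h\le b$ and $k\le n$, and apply \eqref{e:mecke} in the reverse direction. The result is
\[
\phi'(r)\le b\lambda^2\,\E\Big[\Phi\sum_{k=1}^{n-1}|\ddot\gamma'_k-\ddot\gamma_k|\,\ind[\gamma'_k=\gamma_k]\Big].
\]
If $\gamma'_k=\gamma_k$, then uniqueness of geodesics forces $\gamma$ and $\gamma'$ to agree up to time $k$. So the only term of the last sum that can be nonzero is the one for the last time at which they agree. By \eqref{e:kick}, that term is at most $4\sqrt b$. Therefore $\phi'(r)\le4b^{3/2}\lambda^2\phi(r)$ for almost every $r$. Since $\phi(0)=1$, the proposition follows.
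\end{proof}

\end{document}
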